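\documentclass[10pt, leqno]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\swapnumbers
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Theorem}[Lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}

\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Der}{D}
\newcommand{\Real}[1]{\mathbf{R}^{#1}}
\newcommand{\Haus}[1]{\mathscr{H}^{#1}}
\newcommand{\Cl}[1]{\mathscr{C}^{#1}}
\newcommand{\OB}{\mathbf{U}}
\newcommand{\CB}{\mathbf{B}}
\newcommand{\Adm}{\mathscr{A}}
\newcommand{\eps}{\varepsilon}

\title{First variation and optimal regularity of submanifolds with bounded mean curvature in the viscosity sense}
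\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a linearly locally contractible topological $m$-submanifold of Euclidean space, of any codimension, whose mean curvature is at most $h$ in the viscosity sense of B.\ White. We prove that $\Gamma$ has locally finite area, that it is a multiplicity one varifold with mean curvature at most $h$, and that its singular set has dimension at most $m-3$. In particular, Lipschitz viscosity solutions of the minimal surface system are stationary, and analytic outside a set of dimension at most $m-4$. Both bounds are sharp. We also answer a question of O.\ Savin by showing that the Dirichlet problem in a ball can fail to have an almost everywhere continuous viscosity solution, in every dimension $m\geq3$ and every codimension $k\geq2$.
\end{abstract}

\section{Introduction}

We show that, for a large class of \emph{singular submanifolds of arbitrary codimension}, the maximum principle alone implies finiteness of the area, the first variation formula and optimal partial regularity.

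The maximum principle in question is the following one. Throughout the paper $2\leq m<n$ and $k=n-m$.

\begin{Definition}[{\cite[2.1]{White}}]\label{mh}
Let $\Omega\subseteq\Real{n}$ be open and $h\geq0$. A relatively closed set $\Gamma\subseteq\Omega$ is an \emph{$(m,h)$ subset of $\Omega$} if
\[
\trace_m\Der^2f(p)\leq h|\nabla f(p)|
\]
whenever $p\in\Gamma$, $f$ is $\Cl{2}$ near $p$ and $f|\Gamma$ has a local maximum at $p$. Here $\trace_m$ is the sum of the $m$ smallest eigenvalues.
\end{Definition}

White proved that supports of varifolds with mean curvature at most $h$, and area blow-up sets of sequences of such varifolds, are $(m,h)$ sets \cite[2.6, 2.8]{White}. A continuous map is a \emph{viscosity solution of the minimal surface system}, in the sense of Savin \cite{Savin}, when its graph is an $(m,0)$ set.\footnote{Savin tests only planes orthogonal to $\nabla f$. This makes no difference, see the beginning of the proof of \ref{green}. By \cite[8.1]{White} one may also assume $\nabla f(p)\neq0$ in \ref{mh}, as is done in \cite{SantilliABP}.} Savin showed that such a map is smooth if it is uniformly close to an affine one. Hence a Lipschitz viscosity solution is smooth outside a closed null set; see \cite{Dimler} for a study of the partial regularity of the various kinds of Lipschitz solutions. Santilli developed a curvature theory for $(m,h)$ sets of finite $\Haus{m}$ measure, obtaining an ABP inequality in every codimension and a weak Harnack inequality in codimension one \cite{SantilliABP,SantilliSph}.

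These works reproduce parts of varifold theory without a first variation formula. We ask whether the formula itself can be recovered. For graphs of codimension one it can, by comparison with the classical solution of the Dirichlet problem. In higher codimension that problem has neither existence nor uniqueness \cite{LO}, and to our knowledge the question has remained open even for Lipschitz graphs.

Some hypothesis is necessary. An $(m+1)$-plane is an $(m,0)$ set of infinite $\Haus{m}$ measure. Three half-hyperplanes of $\Real{m+1}$ meeting at angles smaller than $\pi$ form an $(m,0)$ set, which is stationary with multiplicity one only if the angles are equal. We exclude such examples as follows.

\begin{Definition}\label{unbranched}
A \emph{blow-up} of $\Gamma$ is a limit of sets $(\Gamma-p_j)/r_j$, where $p_j\in\Gamma$, $p_j\to p\in\Gamma$ and $r_j\downarrow0$. We call $\Gamma$ \emph{unbranched} if every blow-up which contains two distinct $m$-dimensional half-planes with a common boundary is equal to their union.
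\end{Definition}

Let $\reg\Gamma$ be the set of points near which $\Gamma$ is an $m$-submanifold of class $\Cl{1,\alpha}$ for some $\alpha>0$, and let $\sing\Gamma=\Gamma\setminus\reg\Gamma$. Our main result assumes neither rectifiability nor any bound on the measure.

\begin{Theorem}[First variation and regularity]\label{main}
Let $\Gamma$ be an unbranched $(m,h)$ subset of $\Omega$. Then $\Gamma$ has locally finite $\Haus{m}$ measure in $\Omega$, and there is a Borel vector field $\mathbf{H}$ with $|\mathbf{H}|\leq h$ such that
\begin{equation}\label{firstvar}
\int_\Gamma\Div_\Gamma X\,d\Haus{m}=-\int_\Gamma\mathbf{H}\bullet X\,d\Haus{m}\quad\textrm{for every $X\in\Cl{1}_c(\Omega,\Real{n})$.}
\end{equation}
The set $\sing\Gamma$ has Hausdorff dimension at most $m-3$, and it is empty if $m=2$. The set $\reg\Gamma$ is locally a graph of class $W^{2,q}$ for every $q<\infty$, and it is real analytic if $h=0$.
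\end{Theorem}

The hypothesis follows from a familiar topological one. We call $\Gamma$ \emph{linearly locally contractible} if for every compact $K\subseteq\Gamma$ there are $\Lambda,r_0>0$ such that $\Gamma\cap\OB(p,r)$ is contractible within $\Gamma\cap\OB(p,\Lambda r)$ for $p\in K$ and $r<r_0$. Bi-Lipschitz and quasisymmetric images of $\Real{m}$ have this property, and the latter may have Hausdorff dimension larger than $m$.

\begin{Corollary}[Topological submanifolds]\label{manifolds}
The conclusions of \ref{main} hold for every $(m,h)$ set which is a linearly locally contractible topological $m$-manifold without boundary.
\end{Corollary}

\begin{Corollary}[Minimal surface system]\label{graphs}
Let $u$ be a locally Lipschitz map from an open subset of $\Real{m}$ to $\Real{k}$. The graph $\Gamma$ of $u$ is an $(m,h)$ set if and only if it satisfies \eqref{firstvar} with $|\mathbf{H}|\leq h$. In that case $\sing\Gamma$ has dimension at most $m-4$, and it is empty if $m\leq3$. In particular, the Lipschitz viscosity solutions of the minimal surface system are exactly the stationary ones.
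\end{Corollary}

Both dimension bounds are attained. For \ref{graphs} take the Lawson--Osserman cone \cite{LO} times $\Real{m-4}$. For \ref{manifolds} take $\Real{m-3}$ times the cone over the minimal $2$-sphere embedded in $\mathbf{S}^6$ by the spherical harmonics of degree three. We do not know whether \ref{manifolds} has an analogue for arbitrary topological manifolds, or for merely continuous graphs.

Savin \cite[\S1]{Savin} raised the question of solving the Dirichlet problem in a ball in a wider class: maps which are continuous almost everywhere, with the viscosity condition imposed on the closure of the graph. For $m=2$ or $k=1$ there are always classical solutions \cite{Osserman,GT}. In all other cases the answer is negative.

\begin{Theorem}[Dirichlet problem]\label{dirichlet}
Let $m\geq3$ and $k\geq2$. There is a smooth map $\varphi:\mathbf{S}^{m-1}\to\Real{k}$ for which no bounded, almost everywhere continuous $u:\OB^m(0,1)\to\Real{k}$ has the following two properties, $\Gamma$ being the closure of its graph:
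\begin{enumerate}
\item the part of $\Gamma$ over $\mathbf{S}^{m-1}$ is the graph of $\varphi$;
\item the part of $\Gamma$ over $\OB^m(0,1)$ is an $(m,0)$ subset of $\OB^m(0,1)\times\Real{k}$.
\end{enumerate}
\end{Theorem}

In particular there is no Lipschitz stationary solution. The nonexistence theorem of \cite{LO} uses homotopically nontrivial maps between spheres and requires $m\geq4$ and $k\geq3$.

We finally describe the proof of \ref{main}. The treatment of flat points follows Savin \cite{Savin} and uses an ABP estimate. It gives no useful bound on the singular set, because $\Haus{m}$ on $\Gamma$ is not known to satisfy a monotonicity formula. We obtain by duality another measure on $\Gamma$, which satisfies the first variation formula for \emph{gradient} vector fields. That is enough for monotonicity, so this measure has an upper semicontinuous density $\Theta$, and $\Theta$ is harmonic on $\reg\Gamma$. Singular points with $\Theta>0$ have tangent cones and form a small set. The main difficulty is the set where $\Theta=0$. We show that truncations of $\Theta/\eps$ are supersolutions across this set, and we apply White's area blow-up argument to them as $\eps\to0$. This bounds the area and produces the cut-off functions which prove \eqref{firstvar}.

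\paragraph*{Notation.} Open and closed balls in $\Real{n}$ are $\OB(p,r)$ and $\CB(p,r)$; a superscript indicates another dimension, and $\omega_m$ is the volume of $\OB^m(0,1)$. Closed sets converge in the local Hausdorff (Kuratowski) sense. A linear $m$-plane $P$ is identified with the orthogonal projection onto it, and $\trace_PA$ is the trace of the bilinear form $A$ on $P$. Thus $\trace_mA=\min_P\trace_PA$. A set is a cone with vertex $p$ if it is invariant under the dilations centered at $p$. In integrals over a submanifold, $\nabla$, $\Div$ and $\Delta$ are the intrinsic operators.

\section{Flat points of $(m,h)$ sets}

In \ref{mh} one may assume that the maximum is strict, by subtracting $|\cdot-p|^4$. Hence a limit of $(m,h_j)$ sets with $h_j\to0$ is an $(m,0)$ set, and blow-ups of $(m,h)$ sets are $(m,0)$ subsets of $\Real{n}$. By a diagonal argument, a blow-up of a blow-up of $\Gamma$ is a blow-up of $\Gamma$. In particular, blow-ups of unbranched sets are unbranched.

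\begin{Lemma}\label{basic}
The following statements hold.
\begin{enumerate}
\item\label{face} If $Z$ is an $(m,0)$ set and $\ell$ is an affine function with $\ell\leq0$ on $Z$, then $Z\cap\{\ell=0\}$ is an $(m,0)$ set.
\item\label{plane} Every nonempty $(m,h)$ set has a blow-up containing an affine $m$-plane.
\item\label{half} An $(m,0)$ set contained in a closed $m$-dimensional half-plane does not meet its boundary.
\item\label{constancy} An $(m,h)$ set contained in an $m$-submanifold $M$ of class $\Cl{1}$ is open in $M$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\eqref{face} If $f$ has a strict local maximum on $Z\cap\{\ell=0\}$ at $p$, then $f+j\ell$ has local maxima on $Z$ converging to $p$ as $j\to\infty$, and it has the same Hessian as $f$.

\eqref{plane} Let $d$ be the least integer such that some blow-up contains a nonempty $(m,0)$ subset $Z$ of $\Real{n}$ lying in an affine $d$-plane $E$. Suppose $a\in E\setminus Z$. Blowing up at a point of $Z$ nearest to $a$, we get an $(m,0)$ set which lies in a $d$-dimensional half-plane and meets its boundary. By \eqref{face} this contradicts the choice of $d$. Hence $Z=E$. Testing with $j\dist(\cdot,E)^2-|\cdot-p|^2$, where $p\in E$ and $j$ is large, gives $d\geq m$.

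\eqref{half} The part in the boundary is an $(m,0)$ set by \eqref{face}, so it is empty by \eqref{plane}.

\eqref{constancy} Otherwise, in a chart of $M$, some open ball disjoint from the set has a point of the set on its boundary. The blow-up at this point contradicts \eqref{half}.
\end{proof}

The last statement is White's constancy theorem \cite{White}. In the rest of this section we write points of $\Real{n}$ as $(x,z)\in\Real{m}\times\Real{k}$.

\begin{Lemma}\label{regular}
If $\Gamma$ is an $(m,h)$ set, then $\reg\Gamma$ is locally a graph of class $W^{2,q}$ for every $q<\infty$, and its mean curvature vector satisfies $|\mathbf{H}|\leq h$ almost everywhere. If $h=0$, it is real analytic.
\end{Lemma}

\begin{proof}
Let $T$ be the tangent plane at $p\in\reg\Gamma$. If $f|\Gamma$ has a local maximum at $p$, so does $f+j\dist(\cdot-p,T)^2-j^{-1}|\cdot-p|^2$. Letting $j\to\infty$ we obtain
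\begin{equation}\label{tangential}
\trace_T\Der^2f(p)\leq h|\nabla f(p)|.
\end{equation}
Write $\Gamma$ locally as the graph of $u\in\Cl{1,\alpha}(B,\Real{k})$ over a closed ball $B$, let $g$ be the induced metric and let $u_l$ be a component of $u$. By \eqref{tangential} with $f=\pm(z_l-\phi(x))$, there is $C$ such that $g^{ij}\Der_{ij}\phi\geq-C$ at interior maxima of $u_l-\phi$, and $g^{ij}\Der_{ij}\phi\leq C$ at interior minima. For $\lambda>0$ let $\phi$ be the classical solution of
\[
g^{ij}\Der_{ij}\phi=\lambda(\phi-u_l),\qquad\phi=u_l\ \textrm{on $\partial B$}.
\]
Then $\lambda|\phi-u_l|\leq C$. The interior $W^{2,q}$ estimates \cite[9.11]{GT} are therefore uniform in $\lambda$, and letting $\lambda\to\infty$ gives $u\in W^{2,q}_{\mathrm{loc}}$.

Thus $\reg\Gamma$ has a second order expansion at almost every point. If this reads $z=Q(x)+o(|x|^2)$ in coordinates adapted to the point, then \eqref{tangential} with $f=e\bullet(z-Q(x))-\delta|x|^2$, $|e|=1$ and $\delta\downarrow0$, gives $|\mathbf{H}|=|\Delta Q|\leq h$. Analyticity for $h=0$ is classical.
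\end{proof}

\begin{Lemma}\label{linear}
Let $\Gamma$ be an unbranched $(m,h)$ set. Suppose $p_j\in\Real{n}$, $p_j\to p\in\Gamma$, $\eps_j\to0$, $r_j/\eps_j\to0$, $O_j$ are rotations, and the sets
\[
\Gamma_j=\OB(0,1)\cap r_j^{-1}O_j(\Gamma-p_j)
\]
satisfy $\Gamma_j\subseteq\{|z|\leq\eps_j\}$ and $\dist(0,\Gamma_j)\to0$. Then a subsequence of
\[
G_j=\{(x,z/\eps_j):(x,z)\in\Gamma_j\}
\]
converges in $\OB^m(0,1)\times\Real{k}$ to the graph of a harmonic map.
\end{Lemma}

\begin{proof}
We may assume $G_j\to G$. By \ref{basic}\eqref{constancy}, $\Gamma_j$ converges to the whole unit disc of $\Real{m}$. So the fibers $G(x)$ are nonempty and compact.

\emph{Step 1.} Fix $\rho<1$ and $M<\infty$. We claim that there are $\delta_j\to0$ with the following property. Suppose $v$ is harmonic and $|y-v(x)|^2-\phi(x)$ has a local maximum on $G_j$ at a point where $|x|\leq\rho$ and $v$, $\Der v$, $\Der^2v$, $\Der\phi$, $\Der^2\phi$ are bounded by $M$. Then
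\begin{equation}\label{almostsub}
\Delta\phi\geq-\delta_j\quad\textrm{at that point.}
\end{equation}
Indeed, let $f=|z/\eps_j-v(x)|^2-\phi(x)$. Since $\Gamma_j$ is an $(m,hr_j)$ set and $|\nabla f|\leq C/\eps_j$, there is a plane $P$, with an orthonormal basis $(e_i',e_i'')\in\Real{m}\times\Real{k}$, such that
\[
2\sum_{i=1}^m|e_i''/\eps_j-\Der v(e_i')|^2-2(y-v)\bullet\trace_P\Der^2v-\trace_P\Der^2\phi\leq Chr_j/\eps_j.
\]
It follows that $|e_i''|\leq C\eps_j$, so $P$ is within $C\eps_j$ of $\Real{m}$. Dropping the first sum we get \eqref{almostsub}. Passing to the limit at strict maxima, we see that the upper semicontinuous function
\begin{equation}\label{envelope}
x\mapsto\max\{|y-v(x)|^2:y\in G(x)\}
\end{equation}
is subharmonic wherever $v$ is harmonic.

\emph{Step 2.} We show that every fiber is a single point. Suppose instead that the diameter $d$ of $K=G(x_0)$ is positive, and let $y_1,y_2\in K$ with $|y_1-y_2|=d$. Move the origin to $x_0$ and replace $r_j,\eps_j$ by $s_jr_j,\eps_j/s_j$, where $s_j\to0$ slowly. The hypotheses are preserved, so after passing to a subsequence we may assume
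\[
\{0\}\times K\subseteq G\subseteq\OB^m(0,1)\times K.
\]
The unique point of $K$ farthest from $c=2y_2-y_1$ is $y_1$. The function \eqref{envelope} with $v=c$ attains its maximum at $0$, so it is constant. Hence $\OB^m(0,1)\times\{y_1\}\subseteq G$. For $a\in\OB^m(0,1/2)$ put
\[
\psi_j(a)=\max\{|y-c|^2-\tfrac12|x-a|^2:(x,y)\in G_j,\ |x|\leq3/4\}.
\]
All maximizers lie within $\sigma_j$ of $(a,y_1)$, where $\sigma_j\to0$ is independent of $a$. The function $\psi_j(a)+|a|^2/2$ is convex. Let $a$ be a point where it is twice differentiable, with Hessian $\Lambda$ having eigenvalues $\lambda_i\geq0$, and let $(x,y)$ be a maximizer. The gradient of the convex function at $a$ is $x$.

Let $A$ be the matrix with the same eigenvectors as $\Lambda$ and with eigenvalues $\alpha_i=\min\{1/\lambda_i,m+1\}$. For $(x',y')\in G_j$ near $(x,y)$ and $a'=a+A(x'-x)$ we have
\[
|y'-c|^2\leq\psi_j(a')+\tfrac12|x'-a'|^2,
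\]
with equality at $(x,y)$. As a function of $x'$, the right side has a second order expansion at $x$ with gradient $x-a$ and Hessian $A\Lambda A-2A+I$. This Hessian is bounded in terms of $m$, since $\lambda_i\alpha_i^2\leq\alpha_i$. Applying \eqref{almostsub} to the Taylor polynomial plus an arbitrarily small multiple of $|x'-x|^2$, we obtain
\[
-\delta_j\leq\sum_i(\lambda_i\alpha_i^2-2\alpha_i+1)\leq m-\sum_i\alpha_i.
\]
For large $j$ this forces $\alpha_i=1/\lambda_i$, and the arithmetic-geometric mean inequality gives $\det\Lambda\geq(1+\delta_j/m)^{-m}$. This holds for almost every $a$. The gradient of a convex function is injective on the set where the Hessian is positive definite. By the area formula \cite[3.1.8, 3.2.5]{Federer}, the set
\[
\{x\in\CB^m(0,\tfrac12+\sigma_j):\textrm{$(x,y)\in G_j$ for some $y$ with $|y-y_1|\leq\sigma_j$}\}
\]
has measure at least $(1-o(1))2^{-m}\omega_m$. The same is true for $y_2$, so the two sets intersect for large $j$.

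We have found $(x_j,y_{1,j}),(x_j,y_{2,j})\in G_j$ with $y_{i,j}\to y_i$. A subsequence of $\eps_j^{-1}(\Gamma_j-(x_j,\eps_jy_{1,j}))$ converges to a rotated blow-up $Y$ of $\Gamma$, and
\[
\{0,(0,y_2-y_1)\}\subseteq Y\subseteq\Real{m}\times(K-y_1).
\]
The function $z\bullet(y_1-y_2)$ is nonpositive on $K-y_1$ and vanishes there only at $0$. By \ref{basic}\eqref{face}\eqref{constancy}, $Y$ contains $\Real{m}\times\{0\}$. As $\Gamma$ is unbranched, $Y$ equals this plane, a contradiction.

\emph{Step 3.} Now $G$ is the graph of a continuous map $w$. On any ball compactly contained in $\OB^m(0,1)$ let $v$ be the harmonic map with boundary values $w$. By Step 1, $|w-v|^2$ is subharmonic, so $w=v$.
\end{proof}

\begin{Remark}
The test functions and the scheme of this proof are those of \cite[\S2]{Savin}. The blow-up in Step 2 replaces the graph property, or the mass bound, assumed there.
\end{Remark}

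\begin{Theorem}\label{flat}
Let $\Gamma$ be an unbranched $(m,h)$ set.
\begin{enumerate}
\item\label{epsreg} If a blow-up $\lim(\Gamma-p_j)/r_j$ contains an affine $m$-plane, then $p_j\in\reg\Gamma$ for large $j$.
\item\label{nosubset} No nonempty $(m,h)$ subset of an open set is contained in $\sing\Gamma$. In particular, $\reg\Gamma$ is dense in $\Gamma$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $p=\lim p_j$. Arguing by contradiction with \ref{linear} and the interior $\Cl{2}$ estimate for harmonic maps, we find $\eta\leq1/4$ and $C$ depending only on $n$, and $\eps_0>0$, such that the following holds. If $q\in\Gamma\cap\OB(p,\eps_0)$, $\eps\leq\eps_0$, $r\leq\eps_0\eps$ and $\Gamma\cap\OB(q,r)$ lies within $\eps r$ of an $m$-plane $q+T$, then $\Gamma\cap\OB(q,\eta r)$ lies within $\eps\eta r/2$ of a plane $q+T'$ with $\|T-T'\|\leq C\eps$.

The given blow-up is an $m$-plane $T$, because $\Gamma$ is unbranched. Fix $\eps$ small and then $j$ large. The statement above can be iterated at every $q\in\Gamma\cap\OB(p_j,r_j)$, starting from $r=r_j$. It gives planes $T_q$ with $\|T_q-T\|\leq C\eps$ and
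\begin{equation}\label{taylor}
\dist(q'-q,T_q)\leq C\eps r_j^{-\alpha}|q'-q|^{1+\alpha}\quad\textrm{for $q'\in\Gamma\cap\OB(q,r_j)$,}
\end{equation}
where $\eta^\alpha=1/2$. Hence near $p_j$ the set $\Gamma$ is a Lipschitz graph over a closed set $E\subseteq T$. Suppose $E$ is not a neighbourhood of the projection of $p_j$. Then a small open ball in $T\setminus E$ has on its boundary the projection of some $q\in\Gamma$ close to $p_j$. A blow-up at $q$ lies in a half-plane of $T_q$ with $0$ on its boundary, contrary to \ref{basic}\eqref{half}. So $E$ is a neighbourhood, and the graph is $\Cl{1,\alpha}$ by \eqref{taylor}. This proves \eqref{epsreg}.

If $Z\subseteq\Gamma$ is a nonempty $(m,h)$ set, then by \ref{basic}\eqref{plane} some blow-up of $\Gamma$ with centers in $Z$ contains an $m$-plane. So $Z$ meets $\reg\Gamma$. Density follows by taking for $Z$ the part of $\Gamma$ in an open set.
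\end{proof}

\section{Invariant measures}

\begin{Definition}
Let $\Adm_h$ be the compact set of pairs $(P,H)$, where $P$ is a linear $m$-plane, $H\in P^\perp$ and $|H|\leq h$. For $f\in\Cl{2}$ put
\[
Lf(p,P,H)=\trace_P\Der^2f(p)+H\bullet\nabla f(p).
\]
Let $U\subseteq\Real{n}$ be open, let $W$ be a nonnegative Radon measure on $U\times\Adm_h$ and let $\|W\|$ be its projection to $U$. We say that $W$ is \emph{invariant} in $U$ if $\int Lf\,dW=0$ for all $f\in\Cl{2}_c(U)$, and \emph{excessive} in $U$ if $\int Lf\,dW\leq0$ for all nonnegative $f\in\Cl{2}_c(U)$.
\end{Definition}

We shall use the chain rule
\begin{equation}\label{chain}
L(\gamma\circ f)=\gamma'(f)Lf+\gamma''(f)|P\nabla f|^2.
\end{equation}
A submanifold of locally finite area which satisfies \eqref{firstvar}, with $\mathbf{H}$ normal and $|\mathbf{H}|\leq h$, \emph{induces} an invariant measure. This is the image of its area measure under $p\mapsto(p,T_p,\mathbf{H}(p))$, where $T_p$ is the tangent plane. Invariant measures are analogous to the adjoint solutions of nondivergence equations \cite{Bauman}. The next lemma uses a Hahn--Banach argument of a kind familiar from the theory of hulls, compare \cite{DS,HL}.

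\begin{Lemma}\label{green}
Let $\Gamma$ be an $(m,h)$ subset of $\Omega$, let $U=\OB(c,\rho)$ with $\overline U\subseteq\Omega$ and $h\rho\leq m/2$, and let $q\in\Gamma\cap U$. There is a finite measure $W\geq0$ on $(\Gamma\cap U)\times\Adm_h$ such that
\[
\int Lf\,dW=-f(q)\quad\textrm{for every $f\in\Cl{2}_c(U)$.}
\]
\end{Lemma}

\begin{proof}
Suppose $f|\Gamma$ has a local maximum at $p$. Testing \ref{mh} with $e^{jf}$ gives planes $P_j$ with
\[
\trace_{P_j}\Der^2f(p)+j|P_j\nabla f(p)|^2\leq h|\nabla f(p)|.
\]
A limit plane $P$ is orthogonal to $\nabla f(p)$ and satisfies $\trace_P\Der^2f(p)\leq h|\nabla f(p)|$. Therefore $Lf(p,P,H)\leq0$ for some $(P,H)\in\Adm_h$.

Let $\mathscr{K}=(\Gamma\cap\overline U)\times\Adm_h$ and $N(\phi)=\max\{0,\max_{\mathscr{K}}\phi\}$. The function $g=|\cdot-c|^2-\rho^2$ satisfies $Lg\geq m$ on $\mathscr{K}$. If $f\in\Cl{2}_c(U)$ and $t>N(-Lf)/m$, then $L(f+tg)>0$ on $\mathscr{K}$. So the maximum of $f+tg$ on $\Gamma\cap\overline U$ is attained on $\partial U$, where it is zero. Hence
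\[
f(q)\leq m^{-1}\rho^2N(-Lf).
\]
Thus $-Lf\mapsto f(q)$ is a well defined linear functional on a subspace of $\Cl{0}(\mathscr{K})$. It has an extension dominated by $m^{-1}\rho^2N$. Such an extension is positive, so it is a measure.
\end{proof}

The proof of White's area blow-up theorem \cite[2.6]{White} applies to excessive measures.

\begin{Lemma}\label{blowup}
Let $W_j$ be excessive in $U$ and concentrated on a relatively closed set $\mathscr{K}\subseteq U\times\Adm_h$. Let $Z$ be the set of points of $U$ having no neighbourhood $V$ with $\sup_j\|W_j\|(V)<\infty$. If $f|Z$ has a local maximum at $p$, then $Lf\leq0$ at some point of $\mathscr{K}$ over $p$.

In particular $Z$ is an $(m,h)$ subset of $U$. Taking $W_j=jW$, the same conclusions hold for $\spt\|W\|$ whenever $W$ is excessive.
\end{Lemma}

\begin{proof}
Suppose not. After subtracting $|\cdot-p|^4$ from $f$ and adding a constant, we find $r,c>0$ such that $Lf\geq c$ on the part of $\mathscr{K}$ over $\CB(p,r)$, $f(p)>0$, and the compact set
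\[
K=\{f\geq0\}\cap\CB(p,r)\setminus\OB(p,r/2)
\]
is disjoint from $Z$. Let $0\leq\zeta\in\Cl{\infty}_c(\OB(p,r))$ be equal to $1$ on $\CB(p,r/2)$. Testing with $\zeta f_+^3$ and using \eqref{chain}, we get
\[
3c\int_{\OB(p,r/2)}f_+^2\,d\|W_j\|\leq C\|W_j\|(K).
\]
The right side is bounded in $j$, which contradicts $p\in Z$.
\end{proof}

\begin{Lemma}\label{monotone}
Let $W$ be invariant in $U$. Then $e^{hr}r^{-m}\|W\|(\CB(p,r))$ is nondecreasing in $r$ as long as $\CB(p,r)\subseteq U$. If $h=0$, $U=\Real{n}$ and this ratio is constant, then $\spt\|W\|$ is a cone with vertex $p$.
\end{Lemma}

\begin{proof}
Let $p=0$. The usual proof of the monotonicity identity \cite[\S17, \S40]{Simon} uses only the vector fields $\gamma(|x|)x$, and these are gradients of compactly supported functions. So it applies to $W$. If the ratio is constant, the identity gives $x\in P$ for $W$ almost all $(x,P,H)$.

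In that case let $Z=\spt\|W\|\neq\varnothing$. Apply \ref{blowup} to $e^{jf}$ with $\mathscr{K}=\{x\in P\}$ and let $j\to\infty$. This shows that $\nabla f(x)\bullet x=0$ at every local maximum $x$ of $f|Z$. Fix $a\in\Real{n}$ and put $D(t)=\dist(ta,Z)^2$. If $x\in Z$ is nearest to $ta$, then $(ta-x)\bullet x=0$. At every $t>0$ where $D$ is differentiable we therefore have
\[
tD'(t)=2(ta-x)\bullet ta=2D(t).
\]
So $D(t)=t^2D(1)$, and $Z$ is a cone.
\end{proof}

\begin{Remark}\label{tangent}
Monotonicity has its usual consequences. Locally $\|W\|(\CB(p,r))\leq Cr^m$, and the density
\[
\Theta(p)=\lim_{r\to0}\frac{\|W\|(\CB(p,r))}{\omega_mr^m}
\]
exists, is locally bounded and is upper semicontinuous. Let $\Theta(p)>0$ and $r_j\downarrow0$. The images of $r_j^{-m}W$ under $(x,P,H)\mapsto((x-p)/r_j,P,r_jH)$ subconverge to a \emph{tangent measure} $W'$. It is invariant in $\Real{n}$ with $h=0$, and $\|W'\|(\CB(0,r))=\Theta(p)\omega_mr^m$ for all $r$. Its density satisfies $\Theta'(x)\geq\limsup\Theta(q_j)$ whenever $(q_j-p)/r_j\to x$.
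\end{Remark}

\begin{Lemma}\label{harmonic}
Let $\Gamma$ be an $(m,h)$ subset of $U$, let $R=\reg\Gamma$, and let $W$ be invariant in $U$ with $\spt\|W\|\subseteq\Gamma$. Then $\|W\|=\Theta\Haus{m}$ on $R$, and $\Theta|R$ is a continuous, weakly harmonic function of class $W^{1,2}_{\mathrm{loc}}(R)$. On each component of $R$ it is either positive or identically zero. Moreover
\begin{equation}\label{LisDelta}
\int_{R\times\Adm_h}b\,Lf\,dW=\int_Rb\,\Theta\,\Delta f\,d\Haus{m}
\end{equation}
for all $f\in\Cl{2}_c(U)$ and all bounded Borel functions $b$ on $R$.
\end{Lemma}

\begin{proof}
By \ref{tangent}, $\|W\|=\theta\Haus{m}$ on $R$ with $\theta$ locally bounded. Work in a chart where $R$ is the graph $z=u(x)$, with $u\in W^{2,q}$ and $q>m$. Let $\psi(x)\in W^{2,q}$ have compact support. Since $\theta$ is bounded, mollifying $u$ and $\psi$ shows that $\int Lf\,dW=0$ for each of the functions
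\[
\psi|z-u|^2,\qquad\psi\,(z_l-u_l),\qquad\psi,
\]
cut off in $z$ away from the graph.

For the first, $Lf=2\psi\sum_l|P\nabla(z_l-u_l)|^2$ on $R$. Hence $P$ is the tangent plane of $R$, $W$ almost everywhere, and consequently $Lf=\Delta f+(H-\mathbf{H})\bullet\nabla f$. The second function vanishes on $R$, and both $H$ and $\mathbf{H}$ are normal. So the conditional mean of $H$ over almost every point is $\mathbf{H}$. This proves \eqref{LisDelta}. The third function gives $\int_R\theta\Delta\psi=0$.

In the chart, $\Delta\psi=g^{ij}\Der_{ij}\psi+\mathbf{H}\bullet(\Der\psi,0)$ has continuous leading coefficients and bounded first order ones. Let $B$ be a coordinate ball, $\zeta\in\Cl{\infty}_c(B)$ and $X\in\Cl{\infty}_c(B,\Real{m})$. By \cite[9.15]{GT} there is $\psi\in W^{2,q}\cap W^{1,2}_0(B)$ with $\sqrt{\det g}\,\Delta\psi=\sum_i\Der_iX^i$, and $\|\psi\|_{W^{1,2}}\leq C\|X\|_{L^2}$. From $\int_R\theta\Delta(\zeta\psi)=0$ we obtain
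\[
\Big|\int_B\theta\zeta\sum_i\Der_iX^i\,dx\Big|\leq C\|X\|_{L^2}.
\]
Hence $\theta\in W^{1,2}_{\mathrm{loc}}(R)$ and $\theta$ is weakly harmonic. By the theorems of De Giorgi and Moser \cite[8.20, 8.22]{GT}, it is continuous, and positive or zero on each component. In particular $\theta=\Theta$.
\end{proof}

\section{Proof of \ref{main}, \ref{manifolds} and \ref{graphs}}

The first lemma is the central step. It requires nothing of the singular points where the density vanishes.

\begin{Lemma}\label{removal}
Let $\Gamma$ be an unbranched $(m,h)$ subset of $U$ and let $W$ be invariant in $U$, with $\spt\|W\|\subseteq\Gamma$ and
\[
\Haus{m-2}(\sing\Gamma\cap\{\Theta>0\})=0.
\]
Let $M$ be a component of $\reg\Gamma$ which meets $\spt\|W\|$. Then $M$ has locally finite $\Haus{m}$ measure in $U$, and
\begin{equation}\label{component}
\int_M(\Div X+\mathbf{H}\bullet X)\,d\Haus{m}=0\quad\textrm{for every $X\in\Cl{1}_c(U,\Real{n})$.}
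\end{equation}
\end{Lemma}

\begin{proof}
Let $R=\reg\Gamma$. Integrals over subsets of $R$ are taken with respect to $\Haus{m}$.

\emph{Step 1.} Fix $\eps>0$ and an open set $V$ with compact closure in $U$. The set $K=\overline V\cap\sing\Gamma\cap\{\Theta\geq\eps\}$ is compact and $\Haus{m-2}$ null. Cover it by finitely many balls with $\sum r_i^{m-2}$ small, and take the minimum of the standard cut-off functions of these balls. Since $\|W\|(\CB(p,r))\leq Cr^m$, we obtain Lipschitz functions $0\leq\zeta_j\leq1$ which vanish near $K$, tend to $1$ on $R$, and satisfy
\begin{equation}\label{cutoff}
\int_R\Theta|\nabla\zeta_j|^2\to0.
\end{equation}
The set $\overline V\cap\{\Theta\geq\eps\}\cap\spt\zeta_j$ is a compact subset of $R$. So for $\phi\in\Cl{1}_c(V)$ we may test the equation $\Delta\Theta=0$ with $\phi^2\zeta_j^2(\Theta-\eps)_+$. This gives
\[
\int_{R\cap\{\Theta>\eps\}}\phi^2\zeta_j^2|\nabla\Theta|^2\leq4\int_R\Theta^2|\nabla(\phi\zeta_j)|^2.
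\]
The right side is bounded in $j$. Hence $|\nabla\Theta|^2$ is integrable on $R\cap\{\Theta>\eps\}$ over compact subsets of $V$.

Let $\gamma$ be smooth and vanish on $[0,\eps]$, and let $f\in\Cl{2}_c(V)$. Integrating by parts and testing $\Delta\Theta=0$ with $f\zeta_j\gamma'(\Theta)$, we get
\[
\int_R\zeta_j\gamma(\Theta)\Delta f=\int_R\zeta_jf\gamma''(\Theta)|\nabla\Theta|^2+\int_R\big(f\gamma'(\Theta)\nabla\Theta-\gamma(\Theta)\nabla f\big)\bullet\nabla\zeta_j.
\]
The last integrand vanishes where $\Theta\leq\eps$, so its integral tends to zero by \eqref{cutoff}. As $V$ is arbitrary,
\begin{equation}\label{convexid}
\int_R\gamma(\Theta)\Delta f=\int_Rf\gamma''(\Theta)|\nabla\Theta|^2\quad\textrm{for every $f\in\Cl{2}_c(U)$.}
\end{equation}

\emph{Step 2.} Let $\beta:[0,\infty)\to[0,4]$ be smooth, concave and nondecreasing, with $\beta(t)=t$ on $[0,1]$, $\beta''<0$ on $[2,3]$ and $\beta$ constant on $[4,\infty)$. Define $W_\eps=b_\eps W$, where
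\[
b_\eps=\beta(\Theta/\eps)/\Theta\quad\textrm{on $R\cap\{\Theta>0\}$},\qquad b_\eps=1/\eps\quad\textrm{elsewhere.}
\]
Let $\gamma(t)=t/\eps-\beta(t/\eps)$. By \eqref{LisDelta}, the invariance of $W$ and \eqref{convexid},
\begin{equation}\label{key}
\int Lf\,dW_\eps=\frac1\eps\int Lf\,dW-\int_R\gamma(\Theta)\Delta f=\frac1{\eps^2}\int_Rf\beta''(\Theta/\eps)|\nabla\Theta|^2.
\end{equation}
Thus $W_\eps$ is excessive in all of $U$.

From now on $\eps$ runs through the reciprocals of the positive integers. On $R$ we have $\|W_\eps\|=\beta(\Theta/\eps)\Haus{m}\leq4\Haus{m}$. So the set $Z$ associated with this sequence in \ref{blowup} lies in $\sing\Gamma$. It is an $(m,h)$ set, hence empty by \ref{flat}\eqref{nosubset}. Therefore $\|W_\eps\|$ is bounded on each compact set $F\subseteq U$, uniformly in $\eps$. Since $\beta\geq1$ on $[1,\infty)$, it follows that
\begin{equation}\label{finitearea}
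\Haus{m}(F\cap R\cap\{\Theta>0\})<\infty.
\end{equation}
Taking $f\geq0$ with $f=1$ on $F$ in \eqref{key}, we also find
\begin{equation}\label{energy}
\sup_\eps\frac1{\eps^2}\int_{F\cap R\cap\{2\eps\leq\Theta\leq3\eps\}}|\nabla\Theta|^2<\infty.
\end{equation}

\emph{Step 3.} By \ref{harmonic}, $\Theta>0$ on $M$. So $M$ has locally finite measure by \eqref{finitearea}. Let $\chi$ be smooth, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$, and put $\chi_\eps=\chi(\Theta/\eps)$. Given $X$, let $F=\spt X$. By \eqref{energy} and \eqref{finitearea},
\[
\int_{F\cap M}|\nabla\chi_\eps|\leq C\,\Haus{m}(F\cap R\cap\{0<\Theta\leq3\eps\})^{1/2}\to0.
\]
Take $\zeta_j$ from Step 1 with $V\supseteq F$. The field $\zeta_j\chi_\eps X$ has compact support on $M$, so
\[
\int_M\zeta_j\chi_\eps(\Div X+\mathbf{H}\bullet X)=-\int_MX\bullet\nabla(\zeta_j\chi_\eps).
\]
Letting $j\to\infty$ and then $\eps\to0$, we obtain \eqref{component}.
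\end{proof}

\begin{Lemma}\label{cones}
Let $Y$ be a blow-up of an unbranched $(m,h)$ set. Let $W\neq0$ be invariant in $\Real{n}$ with $h=0$. Suppose $Z=\spt\|W\|$ is contained in $Y$, is a cone with vertex $0$, and is invariant under the translations of an $(m-2)$-dimensional subspace $E$. Then $Y$ is an $m$-plane.
\end{Lemma}

\begin{proof}
Recall that $Y$ is an unbranched $(m,0)$ set. We first show that every $p\in Z\setminus E$ with $\Theta(p)>0$ belongs to $\reg Y$. Along a suitable sequence of dilations at $p$ we obtain a tangent measure $W'$ and limits $Z'$, $Y'$ of $Z$, $Y$, with
\[
\spt\|W'\|\subseteq Z'\subseteq Y'.
\]
The set $Z'$ is invariant under the translations of the $(m-1)$-plane $F=E+\mathbf{R}p$. By \ref{blowup} and \ref{monotone}, $\spt\|W'\|$ is an $(m,0)$ set and a cone containing $0$. By \ref{basic}\eqref{half} it does not lie in a single half-plane bounded by $F$. So $Y'$ contains two such half-planes, and it is their union. They are opposite, for otherwise $F$ would be an $(m,0)$ set by \ref{basic}\eqref{face}. Thus $Y'$ is a plane, and $p\in\reg Y$ by \ref{flat}\eqref{epsreg}.

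Consequently \ref{removal} applies to $Y$ and $W$ in $U=\Real{n}\setminus E$. The $(m,0)$ set $Z$ is not contained in $E$, so by \ref{flat}\eqref{nosubset} it meets a component $M$ of $U\cap\reg Y$. By \ref{harmonic}, $M\subseteq Z$. Since $M$ is open in $Y$, it is locally invariant under dilations and under translations along $E$. Its second fundamental form therefore has a kernel of dimension at least $m-1$. It also has trace zero, so it vanishes, and $M$ lies in an $m$-plane $\Pi\supseteq E$.

By \ref{removal}, $M$ induces an invariant measure in $U$. So $U\cap\overline M$ is an $(m,0)$ subset of $U$. Since $\Pi\setminus E$ is connected, \ref{basic}\eqref{constancy} gives $\Pi\subseteq Y$, whence $Y=\Pi$.
\end{proof}

\begin{Lemma}\label{dimension}
Let $\Gamma$ be an unbranched $(m,h)$ subset of $U$ and let $W$ be invariant in $U$ with $\spt\|W\|\subseteq\Gamma$. Then $S=\sing\Gamma\cap\{\Theta>0\}$ has dimension at most $m-3$, and it is empty if $m=2$.
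\end{Lemma}

\begin{proof}
Let $p\in S$, let $W'$ be a tangent measure at $p$ and let $\Sigma=\{\Theta'\geq\Theta(p)\}$. The mass ratios of $W'$ centered at any point tend to $\Theta(p)$ at infinity. By \ref{monotone} they are constant at the points of $\Sigma$, so $\spt\|W'\|$ is a cone with vertex at each of these points. As $0\in\Sigma$, it is invariant under translations along the span of $\Sigma$. It also lies in a blow-up of $\Gamma$ centered at $p$. By \ref{cones} and \ref{flat}\eqref{epsreg}, the span of $\Sigma$ has dimension at most $m-3$. For $m=2$ this means that $S$ is empty.

For $m\geq3$ we conclude by Almgren's stratification argument. Fix $\delta>0$. By \ref{tangent}, for every $p\in S$ there is a positive integer $i$ such that, for $r<1/i$, the set
\[
\{q\in\CB(p,r):\Theta(q)\geq\Theta(p)-1/i\}
\]
lies within $\delta r$ of an $(m-3)$-plane through $p$. Split $S$ into countably many sets on which $i$ is constant and $\Theta$ oscillates by at most $1/i$. Each of them lies within $\delta r$ of an $(m-3)$-plane in every ball of small radius $r$ centered on it. Hence it has dimension at most $m-3+\tau(\delta)$, where $\tau(\delta)\to0$ as $\delta\to0$; see \cite[\S3.4]{SimonETH}.
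\end{proof}

\begin{proof}[Proof of \ref{main}]
The assertions are local, so we work in a ball $U$ as in \ref{green}. Let $M$ be a component of $U\cap\reg\Gamma$, let $q\in M$, and let $W$ be given by \ref{green}. Then $W$ is invariant in $U\setminus\{q\}$. Testing with a function which equals $1$ near $q$ and has small support, we see that the connected set $M\setminus\{q\}$ meets $\spt\|W\|$. By \ref{dimension} and \ref{removal}, $M$ has locally finite measure and satisfies \eqref{component} in $U\setminus\{q\}$. Since $q$ is a regular point, both statements hold in $U$.

Enumerate the components, and let $W_j$ be the invariant measure induced by the union of the first $j$. The set $Z$ of \ref{blowup} lies in $\sing\Gamma$, so it is empty by \ref{flat}\eqref{nosubset}. Hence $\reg\Gamma$ has locally finite measure in $U$. Summing \eqref{component} we obtain \eqref{firstvar} for $\reg\Gamma$.

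The invariant measure induced by $\reg\Gamma$ has density $1$ on $\reg\Gamma$. This set is dense in $\Gamma$, so by upper semicontinuity the density is at least $1$ on all of $\Gamma$. Now \ref{dimension} gives the bound on $\sing\Gamma$. In particular $\Haus{m}(\sing\Gamma)=0$, and \eqref{firstvar} holds for $\Gamma$. The last assertion is \ref{regular}.
\end{proof}

\begin{proof}[Proof of \ref{manifolds}]
We show that $\Gamma$ is unbranched. Suppose $\Gamma_j=(\Gamma-p_j)/r_j$ converges to $Y$, that $Y$ contains a union $Z$ of two distinct half-planes with common boundary, and that $q\in Y\setminus Z$. There is a linear map $\pi:\Real{n}\to\Real{m}$ whose restriction to $Z$ is a bijection with Lipschitz inverse $\sigma$. Let $D=\CB^m(0,\rho)$, with $\rho$ large. Triangulate $D$ finely, send each vertex $v$ to a point of $\Gamma_j$ near $\sigma(v)$, and extend over the skeleta by linear local contractibility. This yields continuous maps $g_j:D\to\Gamma_j$ converging uniformly to $\sigma$.

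Let $N_j$ be the set of points of $\Gamma_j$ at distance less than $1$ from $\sigma(D)$, and let $A_j=N_j\cap\pi^{-1}\{0\}$. For large $j$ the map $\pi\circ g_j$ has degree one at $0$. So $g_j$ defines a nonzero class in $H_m(N_j,N_j\setminus A_j;\mathbf{Z}/2)$. Since $A_j$ is closed in the $m$-manifold $N_j$, such a class is determined by its restrictions to the points of $A_j$ \cite[VI.7.8]{Bredon}. Hence $g_j$ has nonzero degree modulo $2$ at some $a_j\in A_j$.

The points $a_j$ are bounded independently of $\rho$. Choose $q_j\in\Gamma_j$ with $q_j\to q$. By linear local contractibility, $a_j$ and $q_j$ are joined in $\Gamma_j$ by a path lying in a ball independent of $\rho$. If $\rho$ is large, this path avoids $g_j(\partial D)$, and the degree is constant along it. So $q_j\in g_j(D)$, and $q\in Z$, a contradiction.
\end{proof}

\begin{proof}[Proof of \ref{graphs}]
The equivalence follows from \ref{manifolds} and \cite[2.8]{White}. Once \eqref{firstvar} is known, the dimension bound follows by a standard reduction, compare \cite{Dimler}. Apply the proof of \ref{dimension} to the measure induced by $\Gamma$. Since $\Theta\geq1$ on $\Gamma$, the support of a tangent measure is now a whole blow-up $Y$ of $\Gamma$, hence an entire Lipschitz graph. It suffices to show that such a stationary cone is a plane if it is invariant under an $(m-3)$-dimensional subspace $E$.

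The cone $Y\cap E^\perp$ is stationary and three-dimensional. In $E^\perp\cong\Real{n}/E$ it is a Lipschitz graph along the image of $\{0\}\times\Real{k}$. By \ref{manifolds} its singular set has dimension zero, so it is smooth away from the origin. By the theorem of Barbosa and Fischer-Colbrie \cite{Barbosa,FC}, a minimal cone which is an entire graph over $\Real{3}$ and is smooth away from the origin is a plane.
\end{proof}

\section{Proof of \ref{dirichlet}}

We construct a compact minimal submanifold $\Sigma$ which is a graph near its boundary but folds over in the interior. Then we show that no other $(m,0)$ set has the same boundary. The folding is related to the failure of injectivity for harmonic extensions in dimension at least three \cite{Laugesen}. We write $x=(s,z)\in\Real{m-2}\times\Real{2}$ for the independent variable and $y\in\Real{2}\cong\mathbf{C}$ for the first two dependent ones. The remaining components of $\varphi$ will be zero.

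\begin{proof}[Proof of \ref{dirichlet}]
\emph{Step 1.} The real linear maps $A_\lambda y=e^{i\lambda}y+\bar y/2$ have determinant $3/4$. Choose $\kappa>0$ such that the mean of $e^{i\kappa s_1}$ over $\{|s|=1\}$ has modulus less than $1/2$. If $m=3$ take $\kappa=\pi/2$, and otherwise take $\kappa$ large. Then the mean of $A_{\kappa s_1}$ has negative determinant. By integrating time dependent linear vector fields, cut off away from $0$, we obtain a smooth family of diffeomorphisms $V_\lambda$ of $\Real{2}$, $|\lambda|\leq\kappa$, which equal the identity outside a fixed disc and satisfy $\Der V_\lambda(0)=A_\lambda$.

On the slab $D=\CB^{m-2}(0,1)\times\Real{2}$ let $w(s,y)$ be the harmonic map with boundary values $V_{\kappa s_1}(y/t)$ for which $w-y/t$ is bounded. Then $t\Der_yw$ is the bounded harmonic function with boundary values $\Der V_{\kappa s_1}(y/t)$. The harmonic measure of $D$ from the origin is invariant under orthogonal transformations of $s$. So $t\Der_yw(0,0)$ tends to the mean of $A_{\kappa s_1}$ as $t\to\infty$. We fix $t$ such that
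\begin{equation}\label{fold}
\det\Der_yw(0,0)<0.
\end{equation}
Note that $w-y/t$ and its derivatives tend to zero as $|y|\to\infty$.

\emph{Step 2.} The Dirichlet Laplacian on $D$ is invertible between the uniform H\"older spaces. By the implicit function theorem, for small $\delta>0$ there is a smooth map $w_\delta$ with $w_\delta=w$ on $\partial D$ and
\begin{equation}\label{system}
g^{ij}\Der_{ij}w_\delta=0,\qquad g_{ij}=\delta_{ij}+\delta^2\Der_iw_\delta\bullet\Der_jw_\delta,
\end{equation}
and $\|w_\delta-w\|_{\Cl{2,1/2}(D)}\to0$ as $\delta\to0$. The graph $M=\{z=\delta w_\delta(s,y)\}$ is minimal, and $\Sigma=M\cap\{|x|\leq1\}$ is compact.

There are $\sigma,\rho>0$ such that, for all small $\delta$, the equation $w_\delta(s,y)=b$ has exactly one solution $y$ whenever $|s|\geq1-\sigma$ or $|b|\geq\rho$, and $\det\Der_yw_\delta>0$ at this solution. In the first case $w_\delta(s,\cdot)$ is uniformly $\Cl{1}$ close to a bi-Lipschitz diffeomorphism. In the second, solutions exist because $w_\delta-y/t$ is bounded, and they all lie in one disc on which $t\Der_yw_\delta$ is close to the identity.

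For $\delta\rho\leq\sigma/2$ it follows that $\Sigma$ is a smooth graph over the shell $1-\sigma/2\leq|x|\leq1$. Let $\varphi$ be its boundary value. By the maximum principle every component of $\Sigma^\circ=\Sigma\cap\{|x|<1\}$ reaches this shell, so $\Sigma^\circ$ is connected. The projection $\Sigma\to\CB^m(0,1)$ has degree one, while by \eqref{fold} its Jacobian is negative at an interior point. Hence
\begin{equation}\label{overlap}
\textrm{$\Sigma$ has at least two points over each $x$ in some nonempty open set.}
\end{equation}

\emph{Step 3.} Suppose $u$ has the two properties in the statement. Testing with linear functions plus $\eta|\cdot|^2$, $\eta\downarrow0$, we see that the compact set $\Gamma$ lies in the convex hull of the graph of $\varphi$. So $\Gamma\subseteq\Real{m+2}$. By adding large multiples of $\dist(\cdot,\Real{m+2})^2$ to test functions, we may assume $k=2$. Moreover $|z/\delta-y/t|\leq C$ on $\Gamma$. Here and below, constants do not depend on $\delta$. Therefore
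\[
\zeta=z/\delta-w_\delta(s,y)\quad\textrm{satisfies}\quad N=\max_\Gamma|\zeta|\leq C.
\]
Suppose $N>0$. Since $\zeta=0$ on the graph of $\varphi$, the function $f=|\zeta|^2+N^2|s|^2/2$ attains its maximum on $\Gamma$ at a point with $|x|<1$. Let $T$ be the tangent plane of $M$ over the same $(s,y)$, let $P$ be any $m$-plane, and put $\tau=\|P-T\|$. We have $\ker\Der\zeta=T$, and $\trace_T\Der^2w_\delta=0$ by \eqref{system}. Hence, for small $\delta$,
\[
\sum_l|P\nabla\zeta_l|^2\geq c\tau^2/\delta^2,\qquad|\trace_P\Der^2\zeta|\leq C\tau,\qquad\sum_i|P\nabla s_i|^2\geq\tfrac12-C\tau.
\]
It follows that, for small $\delta$ and every $P$,
\[
\trace_P\Der^2f\geq2c\tau^2/\delta^2-CN\tau+N^2/2>0.
\]
This contradicts \ref{mh}. So $N=0$ and $\Gamma\subseteq\Sigma$. As $\Sigma^\circ$ is connected, \ref{basic}\eqref{constancy} gives $\Gamma=\Sigma$. But $\Gamma$ has only one point over each point of continuity of $u$, contrary to \eqref{overlap}.
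\end{proof}

\begin{thebibliography}{San19}

\bibitem[Bar79]{Barbosa} J.~L.~M. Barbosa. An extrinsic rigidity theorem for minimal immersions from $S^2$ into $S^n$. \emph{J. Differential Geom.} 14 (1979).

\bibitem[Bau84]{Bauman} P.~Bauman. Positive solutions of elliptic equations in nondivergence form and their adjoints. \emph{Ark. Mat.} 22 (1984).

\bibitem[Bre93]{Bredon} G.~E. Bredon. \emph{Topology and Geometry}. Springer, 1993.

\bibitem[Dim23]{Dimler} B.~Dimler. Partial regularity for Lipschitz solutions to the minimal surface system. \emph{Calc. Var. Partial Differential Equations} 62 (2023).

\bibitem[DS95]{DS} J.~Duval and N.~Sibony. Polynomial convexity, rational convexity, and currents. \emph{Duke Math. J.} 79 (1995).

\bibitem[Fed69]{Federer} H.~Federer. \emph{Geometric Measure Theory}. Springer, 1969.

\bibitem[FC80]{FC} D.~Fischer-Colbrie. Some rigidity theorems for minimal submanifolds of the sphere. \emph{Acta Math.} 145 (1980).

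\bibitem[GT01]{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.

\bibitem[HL09]{HL} F.~R. Harvey and H.~B. Lawson. Duality of positive currents and plurisubharmonic functions in calibrated geometry. \emph{Amer. J. Math.} 131 (2009).

\bibitem[Lau96]{Laugesen} R.~S. Laugesen. Injectivity can fail for higher-dimensional harmonic extensions. \emph{Complex Variables Theory Appl.} 28 (1996).

\bibitem[LO77]{LO} H.~B. Lawson and R.~Osserman. Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system. \emph{Acta Math.} 139 (1977).

\bibitem[Oss86]{Osserman} R.~Osserman. \emph{A Survey of Minimal Surfaces}. Dover, 1986.

\bibitem[San18]{SantilliABP} M.~Santilli. ABP inequalities for singular submanifolds of bounded mean curvature. arXiv:1809.02198.

\bibitem[San19]{SantilliSph} M.~Santilli. The spherical image of singular varieties of bounded mean curvature. arXiv:1903.10379.

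\bibitem[Sav17]{Savin} O.~Savin. Viscosity solutions and the minimal surface system. arXiv:1705.07948.

\bibitem[Sim83]{Simon} L.~Simon. \emph{Lectures on Geometric Measure Theory}. Australian National University, 1983.

\bibitem[Sim96]{SimonETH} L.~Simon. \emph{Theorems on Regularity and Singularity of Energy Minimizing Maps}. Birkh\"auser, 1996.

\bibitem[Whi16]{White} B.~White. Controlling area blow-up in minimal or bounded mean curvature varieties. \emph{J. Differential Geom.} 102 (2016).

\end{thebibliography}

\end{document}
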